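\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}

\newcommand{\K}{\mathbb K}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\Top}{\mathsf{Top}}
\newcommand{\fV}{\mathfrak V}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{conc}[thm]{Conclusion}

\begin{document}

\title[Quasi-complete LF-spaces need not be complete]
{Quasi-complete inductive limits of Fr\'echet spaces \\
need not be complete}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
 Grothendieck asked in 1955 whether every quasi-complete LF-space is
complete.
 We answer in the negative, by writing down an inductive limit of
separable hilbertizable Fr\'echet spaces which is a Montel space and
a Schwartz space, but is not complete.
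 The same formulas give a quasi-complete counterexample over every
complete nonarchimedean field, and hence among topological vector
spaces with linear topology.
 On the other hand, we prove that the answer is positive for nuclear
LF-spaces.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

 Completeness is easily lost in the passage to a quotient space.
 This one fact accounts for much of the awkwardness of homological
algebra with topological vector spaces.
 The present paper is about how well hidden the loss can be.

 The categorical consequences were worked out by Prosmans~\cite{Pros}
for locally convex spaces and by Positselski~\cite{Pos} for vector
spaces with linear topology.
 In both settings the complete spaces fail to form a quasi-abelian
category.
 Without countability assumptions nothing can be saved, as every
separated space is a quotient of a complete one
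\cite[Proposition~11.1]{RD}, \cite[Theorem~3.1]{Pos}.
 Metrizable spaces cause no trouble \cite[Proposition~1.4]{Pos}, but
their class is not closed under countable direct sums
\cite[Lemma~7.4]{Pos}.
 The first class to be understood is therefore that of the separated
quotients of countable direct sums of complete metrizable spaces.
 In functional analysis these are the \emph{LF-spaces}, the countable
inductive limits of Fr\'echet spaces.

 K\"othe found that an LF-space can be incomplete \cite[\S31.6]{Koe}.
 In his example the defect already shows on a bounded set.
 Grothendieck asked whether this must always be so
\cite[Chapitre~II, p.~137, question non r\'esolue no.~9]{Gr55}:
\begin{quote}
\emph{If all closed bounded subsets of an LF-space are complete, is
the space itself complete?}
\end{quote}
 In other words, is every \emph{quasi-complete} LF-space complete?

 The earlier results point towards a positive answer.
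 Grothendieck himself proved that quasi-complete DF-spaces are complete
\cite{Gr54}, \cite[\S29.5]{Koe}, so no inductive limit of Banach spaces
can be a counterexample.
 Vogt~\cite{Vogt} obtained a positive answer for inductive limits of
K\"othe sequence spaces, and Wengenroth~\cite[Theorem~3.3]{Wen96} for
inductive limits of Fr\'echet--Montel spaces.
 These two theorems only require \emph{regularity}, which is weaker than
quasi-completeness.
 We refer to \cite[pp.~77--78]{Bie} and to the introduction
of~\cite{Weg} for the history of the problem and of its variants,
including some erroneous solutions, and to \cite{Weg,LW,BW} for recent
work on the related exact categories.
 Incomplete Montel spaces, with no LF-structure required, go back to
K\=omura \cite{Kom,AK}.

 We prove the following two results over the real and complex numbers.
\begin{itemize}
\item \emph{There is an incomplete LF-space in which every closed
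bounded set is compact.
 It is a Schwartz space, and its steps are separable Fr\'echet spaces
whose topologies are defined by Hilbert norms}
(Theorem~\ref{main-thm}).
\item \emph{Every regular nuclear LF-space, and in particular every
quasi-complete one, is complete} (Theorem~\ref{nuclear-thm}).
\end{itemize}
 Thus the answer to Grothendieck's question is negative.
 It stays negative for reflexive steps, in contrast with both the Banach
and the Montel case.
 As far as the limit space is concerned, the answer changes between
Schwartz spaces and nuclear spaces.

 The counterexample consists of chains on a three-dimensional lattice
graph.
 The boundary of an edge splits into three summands, which are small in
three different steps.
 As a result, the vertices form a Cauchy filter when they go to infinity
in a suitable way.
 This filter has no limit, because the total mass of a chain is
a continuous linear form.
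 The weights are arranged so that no bounded set can follow the vertices
to infinity.

 Some ingredients are classical.
 Weights that change their growth at a threshold go back to K\"othe and
Grothendieck \cite[\S\S31.5 and~31.7]{Koe}, and
Lemma~\ref{hump-lem} is a form of Grothendieck's argument about bounded
sets in inductive limits.
 The idea of letting a summation map detect the missing point was
suggested by the Roelcke--Dierolf construction, as presented
in~\cite[Section~2]{Pos}.
 The last step in the proof of the nuclear theorem is Wengenroth's
theorem on sequentially retractive spaces.

 The paper is organized as follows.
 Section~\ref{prelim-secn} fixes the terminology.
 The space is defined in Section~\ref{construction-secn}.
 Its bounded sets are located in Section~\ref{bounded-secn} and shown to
have complete closures in Section~\ref{compact-secn}.
 The divergent Cauchy filter appears in Section~\ref{filter-secn},
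together with an application to projective limits of LB-spaces.
 All of this works over nonarchimedean fields too, which allows us to
return to linear topologies in Section~\ref{linear-secn}.
 Nuclear spaces are the subject of Section~\ref{nuclear-secn}, and
Conclusion~\ref{final-conc} sums up.

\section{Inductive Limits of Fr\'echet Spaces} \label{prelim-secn}

 Throughout, $\K$ is either $\mathbb R$ or $\mathbb C$ (the
\emph{archimedean case}), or a field complete with respect to
a nontrivial nonarchimedean absolute value.
 In the latter case all seminorms are required to be ultrametric.
 The reader interested only in the classical problem may take
$\K=\mathbb R$.

 A \emph{Fr\'echet space} is a complete, separated $\K$-vector space
whose topology is defined by countably many seminorms.
 Let $E_1\subset E_2\subset\dotsb$ be Fr\'echet spaces with continuous
inclusions.
 The union $E=\bigcup_rE_r$ is given the topology defined by all
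the seminorms whose restriction to every $E_r$ is continuous.
 If this topology is separated, $E$ is called an \emph{LF-space} with
the \emph{steps}~$E_r$.
 It is called \emph{regular} if each of its bounded subsets is
a bounded subset of some step.

 In the archimedean case, LF-spaces are barrelled and bornological, and
the quasi-complete ones are regular \cite[p.~77]{Bie}.
 So an LF-space is a \emph{Montel space} precisely when its closed
bounded subsets are compact.
 It is a \emph{Schwartz space} if, for every continuous seminorm~$q$,
some neighborhood of zero is totally bounded with respect to~$q$.

 It will be convenient to define the topology of $E_r$ by
a nondecreasing sequence of seminorms $\|\cdot\|_{r,j}$ indexed by
the integers $j>r$.
 For every continuous seminorm $q$ on $E$ there is then a nondecreasing
sequence of integers $\gamma_r>r$ such that
\begin{equation} \label{control-eqn}
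 q(z)\le\gamma_r\|z\|_{r,\gamma_r}
 \qquad\text{for all $r\ge1$ and $z\in E_r$}.
\end{equation}
 We say that such a sequence $\gamma$ \emph{controls}~$q$.

\begin{lem} \label{hump-lem}
 Let $E$ be an LF-space and $p_1,p_2,\dotsc\colon E\to[0,\infty]$ be
functions, each of which is a pointwise supremum of continuous
seminorms.
 Assume that, for every sufficiently large~$R$, some continuous seminorm
on $E_R$ dominates the restrictions of all the $p_i$ with $i\ge R$.
 Then, for every bounded set $B\subset E$, one of the functions $p_i$ is
bounded on~$B$.
\end{lem}

\begin{proof}
 Otherwise there are $z_i\in B$ and continuous seminorms $q_i\le p_i$
on $E$ with $q_i(z_i)>i$.
 Put $q=\sup_iq_i$.
 For large~$R$, the restriction of $q$ to $E_R$ is dominated by
the maximum of $q_1,\dots,q_{R-1}$ and the seminorm from the assumption.
 Hence $q$ is a continuous seminorm on $E$ that is unbounded on~$B$,
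a contradiction.
\end{proof}

 Let $I$ be a countable set, $f\colon I\to\K$ a function, and
$w\colon I\to[0,\infty)$ a weight.
 We put
$$
 \|wf\|=\Bigl(\sum\nolimits_{x\in I}w(x)^2|f(x)|^2\Bigr)^{1/2}
 \qquad\text{or}\qquad
 \|wf\|=\sup\nolimits_{x\in I}w(x)|f(x)|
$$
in the archimedean and the nonarchimedean case, respectively.
 The value $\infty$ is allowed.
 For $S\subset I$, the function equal to $f$ on $S$ and to zero
elsewhere is denoted by $f|_S$, and $\one_x$ is the indicator function
of a point~$x$.
 Notice that $\|wf\|$ is the supremum of $\|wf|_S\|$ over the finite
subsets $S\subset I$.

\begin{lem} \label{weights-lem}
 Let $w>0$ and $w'$ be weights such that $w'/w$ tends to zero at
infinity.
 If $f_i\to0$ pointwise and the sequence $\|wf_i\|$ is bounded, then
$\|w'f_i\|\to0$.
\end{lem}

\begin{proof}
 Given $\eps>0$, we have $w'\le\eps w$ outside a finite set~$S$.
 Then $\|w'f_i\|\le\|w'f_i|_S\|+\eps\|wf_i\|$, and the first summand
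tends to zero.
\end{proof}

\section{The Construction of the Space} \label{construction-secn}

 Consider the graph with the set of vertices
$$
 T=\{(m,n,l)\in\mathbb Z^3\mid 2\le m<n<l\}.
$$
 Its \emph{edges} are the pairs of vertices $e=(t,t')$ in which $t'$ is
obtained from $t$ by adding~$1$ to one of the three coordinates.
 Denote the set of edges by~$\Gamma$.
 We regard $m$, $n$, $l$ as functions on $T$, and also on~$\Gamma$:
\emph{the coordinates of an edge $(t,t')$ are those of its head~$t'$.}
 There are at most $l^2$ vertices and $3l^2$ edges with a given value
of~$l$.

 Every vertex lies on at most six edges.
 So the rule $\partial\one_{(t,t')}=\one_{t'}-\one_t$ defines
a linear map $\partial\colon\K^\Gamma\to\K^T$, continuous in the product
topologies.

\begin{lem} \label{boundary-lem}
 Let $g$ be a function on~$\Gamma$. \par
\textup{(a)} If $g$ is supported in $\{n\le r\}$, then so
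is~$\partial g$.
 If $g$ is supported in $\{n>r\}$, then $\partial g$ is supported in
$\{n\ge r\}$. \par
\textup{(b)} If\/ $\|2^lg\|<\infty$, then
$\|2^l\partial g\|\le6\|2^lg\|$ and\/ $\sum_{t\in T}\partial g(t)=0$.
\end{lem}

\begin{proof}
 Each coordinate of an endpoint of an edge is equal to the same
coordinate of the edge, or less by one.
 This gives~(a).
 The function $\partial g$ is a signed sum of six functions, each of
which is obtained by moving the values of $g$ on the edges of one
direction to their heads, or to their tails.
 This gives the inequality in~(b).
 Finally, $\sum_e|g(e)|<\infty$ because $\sum_e2^{-l}<\infty$, so
the terms of the sum in~(b) cancel in pairs.
\end{proof}

 For every $j\ge1$, define three weights on~$\Gamma$:
$$
 a_j=\begin{cases} l^j2^{-l} & \text{if } j\le n,\\
                   l^j2^{l}  & \text{if } j>n,\end{cases}
 \qquad\quad
 b_j=l^j2^{-l},
 \qquad\quad
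 c_j=\begin{cases} 0        & \text{if } j\le m,\\
                   n^j2^{l} & \text{if } j>m.\end{cases}
$$
 They satisfy
\begin{equation} \label{growth-eqn}
 a_{j+1}\ge l\,a_j,\qquad b_{j+1}=l\,b_j,\qquad c_{j+1}\ge n\,c_j.
\end{equation}

 All our spaces will be subspaces of the complete metrizable space
$\Omega=\K^\Gamma\times\K^\Gamma\times\K^T$, with the product topology.
 \emph{The components of a vector $z\in\Omega$ are always denoted by
$z=(f,g,v)$.}
 For $j>r\ge1$, put
\begin{gather*}
 y_r(z)=v-\partial(g|_{n>r})\,\in\,\K^T,\\
 \|z\|_{r,j}=\max\bigl\{\,\|a_jf\|,\ \|b_jg|_{n\le r}\|,\
 \|c_jg|_{n>r}\|,\ \|2^{l/r}y_r(z)\|\,\bigr\}.
\end{gather*}
 Let $E_r\subset\Omega$ be the space of all vectors $z$ such that
$\|z\|_{r,j}<\infty$ for all $j>r$ and
\begin{itemize}
\item[(A$_r$)] $f+g$ vanishes on the edges with $m>r$;
\item[(B$_r$)] $y_r(z)$ vanishes on the vertices with $n>r$.
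\end{itemize}
 We endow $E_r$ with the topology defined by the seminorms
$\|\cdot\|_{r,j}$.

 By Lemma~\ref{boundary-lem}(a), condition (B$_r$) says equivalently
that $v-\partial g$ vanishes on the vertices with $n>r$.
 So both conditions become weaker as $r$ grows.
 We will also use, for $z\in\Omega$ and $r<R$, the relations
\begin{equation} \label{change-eqn}
 y_R(z)=y_r(z)+\partial(g|_{r<n\le R})
 \qquad\text{and}\qquad
 \|2^lg|_{r<n\le R}\|\le\|c_Rg|_{n>r}\|.
\end{equation}
 The second one holds because an edge with $n\le R$ has $m<R$, and
therefore $c_R\ge2^l$ on it.

\begin{prop} \label{steps-prop}
\textup{(a)} For any $j>r$, every coordinate function of\/ $\Omega$ is
dominated on $E_r$ by a multiple of\/ $\|\cdot\|_{r,j}$. \par
\textup{(b)} For any constants $C_j$, the set\/
$\{z\in E_r\mid\|z\|_{r,j}\le C_j\text{ for all }j>r\}$ is closed
in\/~$\Omega$. \par
\textup{(c)} The space $E_r$ is a Fr\'echet space.
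 In the archimedean case it is separable, and its topology can be
defined by Hilbert norms. \par
\textup{(d)} One has $E_r\subset E_{r+1}$, and the inclusion is
continuous. \par
\textup{(e)} The formula $\sigma(z)=\sum_{t\in T}y_r(z)(t)$ defines
a continuous linear form on~$E_r$.
 These forms agree with the inclusions.
\end{prop}

\begin{proof}
 Part~(a): the values of $f$ are controlled because $a_j>0$.
 For the value of $g$ on an edge, use $b_j>0$ if $n\le r$, use $c_j>0$
if $m\le r<n$, and use (A$_r$) if $m>r$.
 Finally, $v=y_r(z)+\partial(g|_{n>r})$.

 Part~(b): conditions (A$_r$) and (B$_r$) are closed in $\Omega$, and
$\|\cdot\|_{r,j}$ is a supremum of continuous seminorms on~$\Omega$.

 Part~(c): a Cauchy sequence $(z_i)$ in $E_r$ converges in $\Omega$
by~(a).
 Applying~(b) to the vectors $z_{i'}-z_i$ with $i$ fixed and
$i'\to\infty$, we see that it converges in~$E_r$.
 In the archimedean case, $\|\cdot\|_{r,j}$ is equivalent to the norm
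induced by a linear embedding of $E_r$ into a product of four copies
of~$\ell^2$.

 Part~(d): put $R=r+1$ and let $z\in E_r$.
 For $j>R$, the first and the third term of $\|z\|_{R,j}$ do not exceed
$\|z\|_{r,j}$.
 The weight $b_j$ is at most a constant multiple of~$2^l$.
 So by~\eqref{change-eqn} the second term is at most a constant multiple
of $\|z\|_{r,j}$.
 By~\eqref{change-eqn} and Lemma~\ref{boundary-lem}(b), the fourth term
is at most $7\|z\|_{r,j}$.

 Part~(e): we have $|y_r(z)(t)|\le2^{-l/r}\|z\|_{r,j}$ and
$\sum_t2^{-l/r}<\infty$.
 The compatibility follows from~\eqref{change-eqn} and
Lemma~\ref{boundary-lem}(b).
\end{proof}

 From now until the end of Section~\ref{linear-secn}, the letter $E$
denotes the inductive limit $\bigcup_rE_r$ of these particular spaces.
 The inclusion $E\to\Omega$ is continuous, so $E$ is separated.
 Thus $E$ is an LF-space, and $\sigma$ is a continuous linear form
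on it.

\section{Bounded Sets} \label{bounded-secn}

\begin{thm} \label{regular-thm}
 The LF-space $E$ is regular.
\end{thm}

\begin{proof}
 Let $B\subset E$ be a bounded set.
 We will apply Lemma~\ref{hump-lem} to three kinds of functions~$p_i$.
 Each of them is a supremum of seminorms that are continuous
on~$\Omega$, and hence on~$E$.

 \emph{Step~1: the linear conditions.}
 Put $p_i(z)=0$ if $z$ satisfies (A$_i$) and~(B$_i$), and
$p_i(z)=\infty$ otherwise.
 This is the supremum of all positive multiples of the seminorms
$|(f+g)(e)|$ with $m(e)>i$ and $|(v-\partial g)(t)|$ with $n(t)>i$.
 It vanishes on $E_R$ for $i\ge R$.
 So there is $r_0$ such that all the vectors in $B$ satisfy (A$_r$)
and~(B$_r$) for every $r\ge r_0$.

 \emph{Step~2: first estimates for $f$ and~$g$.}
 For any $j$ and~$M$, the seminorms
\begin{equation} \label{global-eqn}
 \|a_jf\|\qquad\text{and}\qquad\|b_jg|_{n\le M}\|
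\end{equation}
are continuous on $E_R$ for all $R\ge M$.
 Hence they are continuous on $E$ and bounded on~$B$.
 Next fix $j$ and put $p_i(z)=\|c_jg|_{n>i}\|$.
 For $i\ge R$, this function is dominated by $\|\cdot\|_{R,R+j}$.
 So there is an integer $M(j)$ such that
\begin{equation} \label{long-eqn}
 \|c_jg|_{n>M(j)}\|\quad\text{is bounded on~$B$}.
\end{equation}

 \emph{Step~3: making the threshold independent of~$j$.}
 Put $r=\max\{r_0,M(r_0+1)\}$.
 We claim that
\begin{equation} \label{uniform-eqn}
 \|c_jg|_{n>r}\|\quad\text{is bounded on $B$ for every~$j$}.
\end{equation}
 Fix $j$ and put $M=M(j)$.
 In view of~\eqref{long-eqn}, only the edges with $r<n\le M$ need to be
considered.
 On those of them with $m\le r_0$, we have $c_j\le M^jc_{r_0+1}$ and
$n>M(r_0+1)$.
 So their contribution is bounded by~\eqref{long-eqn}, applied to
the index $r_0+1$.
 On those with $m>r_0$, we have $g=-f$ by Step~1, and
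$c_j\le l^{j+M}2^l=a_{j+M}$ because $j+M>n$.
 So their contribution is bounded by the first seminorm
in~\eqref{global-eqn}.
 This proves~\eqref{uniform-eqn}.

 \emph{Step~4: the estimate for~$v$.}
 Put $p_i(z)=\|2^{l/i}v|_{n\le r}\|$.
 For $R>r$, the functions $v$ and $y_R(z)$ agree on $\{n\le r\}$ by
Lemma~\ref{boundary-lem}(a).
 Hence $p_i\le\|\cdot\|_{R,R+1}$ whenever $i\ge R>r$.
 The functions $p_i$ decrease with~$i$, so Lemma~\ref{hump-lem} provides
an integer $R>r$ for which $p_R$ is bounded on~$B$.

 For $z\in B$, condition (B$_r$) and Lemma~\ref{boundary-lem}(a) give
$$
 y_r(z)=v|_{n\le r}-\bigl(\partial(g|_{n=r+1})\bigr)\big|_{n\le r},
 \qquad
 y_R(z)=y_r(z)+\partial(g|_{r<n\le R}).
$$
 By~\eqref{change-eqn} and~\eqref{uniform-eqn}, the quantity
$\|2^lg|_{r<n\le R}\|$ is bounded on~$B$.
 Using Lemma~\ref{boundary-lem}(b), we conclude that
$\|2^{l/R}y_R(z)\|$ is bounded on~$B$.
 The other three terms of $\|z\|_{R,j}$ are bounded on $B$
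by~\eqref{global-eqn} and~\eqref{uniform-eqn}.
 Together with Step~1, this says that $B$ is a bounded subset of~$E_R$.
\end{proof}

\section{Closed Bounded Sets are Complete} \label{compact-secn}

 The next lemma says that the topology of $E$ reduces to coordinatewise
convergence on the bounded subsets of the steps, and somewhat more.

\begin{lem} \label{coordinatewise-lem}
 For every continuous seminorm $q$ on $E$ and every $r\ge1$, there is
an index $j>r$ with the following property.
 If a sequence $z_i\in E_r$ tends to zero in\/ $\Omega$ and\/
$\sup_i\|z_i\|_{r,j}<\infty$, then $q(z_i)\to0$.
\end{lem}

\begin{proof}
 Let $\gamma$ control~$q$.
 Put $R=\gamma_r$ and $j=\gamma_R+1$, so that $r<R<\gamma_R<j$.
 Choose an integer $M>R$ and partition $\Gamma$ into the four sets
\begin{alignat*}{2}
 S_1&=\{m>R\}, &\qquad S_2&=\{n\le r\},\\
 S_3&=\{m\le R,\ n>M\}, &\qquad S_4&=\{m\le R,\ r<n\le M\}.
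\end{alignat*}
 Since $S_1\cup S_3\cup S_4=\{n>r\}$, every vector $z\in E_r$ is the sum
of the four vectors
\begin{align*}
 z^{(1)}&=\bigl(f|_{S_1},\ g|_{S_1},\ \partial(g|_{S_1})\bigr),\\
 z^{(2)}&=\bigl(f|_{m\le R},\ g|_{S_2},\ 0\bigr),\\
 z^{(3)}&=\bigl(0,\ g|_{S_3},\ \partial(g|_{S_3})\bigr),\\
 z^{(4)}&=\bigl(0,\ g|_{S_4},\ y_r(z)+\partial(g|_{S_4})\bigr).
\end{align*}
 They depend continuously on $z$ in the topology of~$\Omega$.
 Let $z$ run through the given sequence, and put
$C=\sup_i\|z_i\|_{r,j}$.

 The vector $z^{(1)}$ belongs to $E_r$, with $y_r(z^{(1)})=0$.
 The weight $c_R$ vanishes on $S_1$, so
$\|z^{(1)}\|_{r,R}\le\|a_Rf\|$.
 This tends to zero by~\eqref{growth-eqn} and Lemma~\ref{weights-lem}.
 As $R=\gamma_r$, we get $q(z_i^{(1)})\to0$ from~\eqref{control-eqn}.

 The vector $z^{(2)}$ belongs to $E_R$, with $y_R(z^{(2)})=0$, and
$$
 \|z^{(2)}\|_{R,\gamma_R}\le
 \max\{\|a_{j-1}f\|,\,\|b_{j-1}g|_{n\le r}\|\}.
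$$
 This tends to zero for the same reason, so $q(z_i^{(2)})\to0$.

 The vector $z^{(3)}$ belongs to $E_R$, with $y_R(z^{(3)})=0$.
 By~\eqref{growth-eqn},
$$
 \|z^{(3)}\|_{R,\gamma_R}=\|c_{j-1}g|_{S_3}\|\le
 \|c_jg|_{n>r}\|/M\le C/M.
$$
 Hence $q(z_i^{(3)})\le\gamma_RC/M$.

 On $S_4$ we have $m<j$, so $c_j\ge2^l$ and $\|2^lg|_{S_4}\|\le C$.
 The function $y_M(z^{(4)})=y_r(z)+\partial(g|_{S_4})$ is supported in
$\{n\le M\}$, and $\|2^{l/r}y_M(z^{(4)})\|\le7C$ by
Lemma~\ref{boundary-lem}.
 The ratios $b_{j'}/2^l$ (for every~$j'$) and $2^{l/M}/2^{l/r}$ tend to
zero at infinity.
 Therefore $z^{(4)}\in E_M$, and $z_i^{(4)}\to0$ in $E_M$ by
Lemma~\ref{weights-lem}.
 So $q(z_i^{(4)})\to0$.

 Altogether $\limsup_iq(z_i)\le\gamma_RC/M$, where $M$ is arbitrarily
large.
\end{proof}

\begin{thm} \label{quasi-complete-thm}
\textup{(a)} Every closed bounded subset of $E$ is complete.
 If the field\/ $\K$ is locally compact, then every such subset is
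compact. \par
\textup{(b)} In the archimedean case, $E$ is a Schwartz space.
\end{thm}

\begin{proof}
 Part~(a): by Theorem~\ref{regular-thm}, a bounded subset of $E$ lies in
a set of the form
$Q=\{z\in E_r\mid\|z\|_{r,j}\le C_j\text{ for all }j>r\}$.
 The inclusion $E\to\Omega$ is continuous.
 Conversely, by Lemma~\ref{coordinatewise-lem}, any sequence in $Q-Q$
tending to zero in $\Omega$ tends to zero in~$E$.
 As $\Omega$ is metrizable, it follows that $E$ and $\Omega$ induce
the same uniform structure on~$Q$.
 By Proposition~\ref{steps-prop}(a,\,b), the set $Q$ is closed in
$\Omega$ and every coordinate is bounded on it.
 So $Q$ is complete, and it is compact if $\K$ is locally compact.

 Part~(b): let $q$ be a continuous seminorm.
 For every~$r$, let $U_r\subset E_r$ be the unit ball of the norm
$\|\cdot\|_{r,j}$, with $j$ provided by Lemma~\ref{coordinatewise-lem}.
 By Proposition~\ref{steps-prop}(a), any sequence in $U_r$ has
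a subsequence converging in~$\Omega$.
 Applying the lemma to differences of its terms, we see that such
a subsequence is Cauchy for~$q$.
 Thus $U_r$ is totally bounded for~$q$.
 Choose $\eps_r>0$ such that $q\le2^{-r}$ on $\eps_rU_r$.
 The set $W=\bigcup_N\sum_{r\le N}\eps_rU_r$ is a neighborhood of zero
in~$E$.
 For every~$N$, it lies within $q$-distance $2^{-N}$ of the totally
bounded set $\sum_{r\le N}\eps_rU_r$.
 Hence $W$ is totally bounded for~$q$.
\end{proof}

\section{A Cauchy Filter without a Limit} \label{filter-secn}

 For every vertex $t$, consider the vector $z_t=(0,0,\one_t)$.
 It belongs to $E_r$ for $r\ge n(t)$, and $\sigma(z_t)=1$.

\begin{lem} \label{edge-lem}
 Let $q$ be a continuous seminorm on $E$ controlled by~$\gamma$.
 Let $e=(t,t')$ be an edge whose coordinates $(m,n,l)$ satisfy
$m\ge\gamma_1$ and $n\ge\gamma_m$.
 Then
$$
 q(z_{t'}-z_t)\le3\gamma_n\,l^{\gamma_n}\,2^{-l}.
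$$
\end{lem}

\begin{proof}
 The vector $z_{t'}-z_t=(0,0,\partial\one_e)$ is the sum of
$$
 z'=(-\one_e,\,\one_e,\,\partial\one_e),\qquad
 z''=(\one_e,\,0,\,0),\qquad
 z'''=(0,\,-\one_e,\,0).
$$
 We have $y_1(z')=y_m(z'')=y_n(z''')=0$, and one sees from
the definition that $z'\in E_1$, \ $z''\in E_m$, and $z'''\in E_n$.
 As $\gamma_1\le m<n$ and $\gamma_m\le n$, the weights on the edge $e$
are $c_{\gamma_1}=0$, \ $a_{\gamma_1}=l^{\gamma_1}2^{-l}$, and
$a_{\gamma_m}=l^{\gamma_m}2^{-l}$.
 Hence
$$
 \|z'\|_{1,\gamma_1}=l^{\gamma_1}2^{-l},\qquad
 \|z''\|_{m,\gamma_m}=l^{\gamma_m}2^{-l},\qquad
 \|z'''\|_{n,\gamma_n}=l^{\gamma_n}2^{-l}.
$$
 It remains to apply~\eqref{control-eqn} and the inequalities
$\gamma_1\le\gamma_m\le\gamma_n$.
\end{proof}

 For a nondecreasing sequence $\kappa$ of positive integers, put
$$
 T_\kappa=\{(m,n,l)\in T\mid
 m\ge\kappa_1,\ n\ge\kappa_m,\ l\ge\kappa_n\}.
$$
 These sets are nonempty and shrink as $\kappa$ grows.
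 So they form a base of a filter $\mathcal F$ on~$T$.
 Every vertex lies outside one of them.

\begin{lem} \label{connected-lem}
 Any two vertices in $T_\kappa$ can be joined by a path all of whose
vertices lie in~$T_\kappa$.
\end{lem}

\begin{proof}
 Choose successively integers $m^*<n^*<l^*$, each exceeding
the corresponding coordinate of both vertices, so that
$n^*\ge\kappa_{m^*}$ and $l^*\ge\kappa_{n^*}$.
 Starting from either vertex, raise the coordinate $l$ to~$l^*$, then
$n$ to~$n^*$, and then $m$ to~$m^*$.
 As $\kappa$ is nondecreasing, this path stays in~$T_\kappa$.
\end{proof}

\begin{thm} \label{main-thm}
 The LF-space $E$ is regular and quasi-complete, but not complete.
 Over $\mathbb R$ or\/ $\mathbb C$, it is a Montel space and a Schwartz
space, and its steps are separable Fr\'echet spaces whose topologies are
defined by Hilbert norms.
\end{thm}

\begin{proof}
 In view of Proposition~\ref{steps-prop} and
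Theorems~\ref{regular-thm} and~\ref{quasi-complete-thm}, only
the incompleteness remains to be proved.

 We claim that the family $(z_t)$ is Cauchy along~$\mathcal F$.
 Let $q$ be a continuous seminorm controlled by~$\gamma$, and
let $\eps>0$.
 Choose a nondecreasing sequence $\kappa\ge\gamma$ such that
$$
 3\gamma_n\,l^{\gamma_n}\,2^{-l}\le2^{-l/2}
 \ \text{ for all $n\ge1$ and $l\ge\kappa_n$},
 \qquad
 \sum\nolimits_{l\ge\kappa_1}3l^2\,2^{-l/2}<\eps.
$$
 By Lemma~\ref{connected-lem}, any two vertices $s$, $s'\in T_\kappa$
are joined by a path in $T_\kappa$, which can be assumed to use no edge
twice.
 The head of every edge $(t,t')$ of this path lies in~$T_\kappa$.
 So this edge has $l\ge\kappa_1$, and $q(z_{t'}-z_t)\le2^{-l/2}$ by
Lemma~\ref{edge-lem}.
 There are at most $3l^2$ edges with a given value of~$l$.
 Summing along the path, we obtain $q(z_s-z_{s'})<\eps$, as claimed.

 Suppose that $z_t$ converges to some $z\in E$ along~$\mathcal F$.
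 Every coordinate of $z_t$ is eventually zero along $\mathcal F$,
so $z=0$.
 But the continuous linear form $\sigma$ takes the value~$1$ on
every~$z_t$, so $\sigma(z)=1$.
 This is a contradiction.
\end{proof}

\begin{rem}
 It may be helpful to see where the three indices come from.
 The vector $z'$ in Lemma~\ref{edge-lem} is small for the norms
$\|\cdot\|_{1,j}$ with $j\le m$, and $z''$ is small for the norms
$\|\cdot\|_{m,j}$ with $j\le n$.
 Both are very large for the norms that come next.
 A neighborhood of zero involves only one norm from each step, so it is
served by choosing first~$m$, then~$n$, and then~$l$.
 A bounded set involves all the norms of one step.
 It is the large values that make Step~3 in the proof of
Theorem~\ref{regular-thm} work.
\end{rem}

 Passing to the dual spaces, we obtain a counterexample for projective
limits.
 Recall that an \emph{LB-space} is an LF-space with Banach steps.

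\begin{cor} \label{dual-cor}
 Over $\mathbb R$ or\/ $\mathbb C$, there is a countable projective
limit of complete LB-spaces with Hilbert steps which is a Montel space,
and in particular barrelled, but is not bornological.
\end{cor}

\begin{proof}
 Let $X$ be the strong dual of~$E$.
 As $E$ is regular, $X$ is the projective limit of the strong duals of
the steps~$E_r$.
 The Fr\'echet space $E_r$ is reflexive, hence distinguished.
 So its strong dual, which is complete, is the inductive limit over $j$
of the duals of the normed spaces $(E_r,\|\cdot\|_{r,j})$, and these
are isomorphic to Hilbert spaces.
 Since $E$ is a Montel space, so is~$X$, and $E$ is the strong dual
of~$X$.
 The strong dual of a bornological space is complete, so $X$ is not
bornological.
 (See \cite[\S\S24--25]{MV} for the general facts used here.)
\end{proof}

\section{Vector Spaces with Linear Topology} \label{linear-secn}

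 Let $k$ be a discrete field.
 As in~\cite{Pos}, we denote by $\Top_k$ the category of topological
$k$-vector spaces in which open subspaces form a base of neighborhoods
of zero.
 A subspace $P$ of such a space $V$ is \emph{linearly precompact} if
its image in $V/U$ is finite-dimensional for every open subspace
$U\subset V$.
 It is \emph{linearly compact} if, in addition, it is separated and
complete.

\begin{thm} \label{linear-thm}
 For every field~$k$, there is a sequence of injective morphisms
$\fV_1\to\fV_2\to\dotsb$ between complete, separated objects of\/
$\Top_k$ with countable bases of neighborhoods of zero whose colimit $V$
in\/ $\Top_k$ has the following properties: \par
\textup{(a)} $V$ is separated, and the closure of every linearly
precompact subspace of $V$ is linearly compact; \par
\textup{(b)} $V$ is not complete.
\end{thm}

\begin{proof}
 Take $\K=k((x))$ with an $x$-adic absolute value, and put $\fV_r=E_r$.
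 The balls of an ultrametric seminorm are $k[[x]]$-submodules, and in
particular $k$-vector subspaces.
 So the spaces $\fV_r$ are of the required kind.

 Let us check that $V=E$ as topological spaces.
 A $k$-subspace $U\subset V$ is open if and only if all
the intersections $U\cap E_r$ are open.
 The balls of continuous seminorms on $E$ have this property.
 Conversely, such a subspace $U$ contains a sum $W=\sum_rW_r$, where
$W_r$ is a ball of some norm $\|\cdot\|_{r,j}$.
 Here $W$ is an absorbing $k[[x]]$-submodule of~$E$.
 The function $q(z)=\inf\{|\lambda|:z\in\lambda W\}$ is a seminorm,
continuous on every step, and $\{q<1\}\subset W$.
 Hence $U$ is open in~$E$.

 Now (b) is a part of Theorem~\ref{main-thm}.
 For~(a), let $P$ be a linearly precompact subspace and $q$
a continuous seminorm.
 Then $P\subset P_0+\{q\le1\}$ with $P_0$ finite-dimensional over~$k$.
 The absolute value is trivial on~$k$, so $q$ is bounded on $P_0$, and
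hence on~$P$.
 Thus $P$ is bounded, and its closure is complete by
Theorem~\ref{quasi-complete-thm}(a).
 The closure is linearly precompact, as it has the same image as $P$ in
every discrete quotient.
\end{proof}

\begin{rem}
 The coproduct $\bigoplus_r\fV_r$ is complete \cite[Lemma~1.2]{Pos},
and $V$ is its quotient by a closed subspace.
 By Theorem~\ref{linear-thm}(b) and \cite[Corollary~8.5]{Pos},
the inclusion of this subspace is not an admissible monomorphism in any
exact structure on the category of complete, separated objects
of~$\Top_k$.
 By part~(a), the defect cannot be detected by linearly precompact
subspaces of the quotient.
 In particular, all Cauchy sequences in $V$ converge, as they span
such subspaces.
\end{rem}

\section{Nuclear LF-Spaces} \label{nuclear-secn}

 In this section $\K$ is $\mathbb R$ or $\mathbb C$, and
$F=\bigcup_rF_r$ is an arbitrary LF-space, with seminorms
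$\|\cdot\|_{r,j}$ as in Section~\ref{prelim-secn}.
 We will show that Theorem~\ref{main-thm} cannot be improved from
Schwartz spaces to nuclear ones.
 No assumption is made on the steps.

 Nuclearity enters only through the following well-known estimate.
 The point is that the bound depends neither on the set nor on
the seminorm.

\begin{lem} \label{entropy-lem}
 Let $B$ be a bounded set and $q$ a continuous seminorm in a nuclear
space.
 Then, for all sufficiently small $\eps>0$, any subset of $B$ whose
points are at mutual $q$-distances greater than~$\eps$ has at most\/
$\exp(\eps^{-3})$ elements.
\end{lem}

\begin{proof}
 There are continuous Hilbert seminorms $q\le q'\le q''$ such that
the induced map between the associated Hilbert spaces is
Hilbert--Schmidt \cite[\S28]{MV}.
 Its $d$-th singular value is $O(d^{-1/2})$, and $B$ is bounded
for~$q''$.
 So there is a constant $C>0$ such that the image of $B$ in the Hilbert
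space of $q'$ lies in the ball of radius~$C$ and, for every~$d$, within
distance $Cd^{-1/2}$ of a subspace of dimension at most~$d$.
 Take $d=\lceil(4C/\eps)^2\rceil$ and project the given points
orthogonally to this subspace.
 Their mutual distances remain greater than $\eps/2$.
 Comparing volumes, there are at most $(1+4C/\eps)^{2d}$ of them, which
is less than $\exp(\eps^{-3})$ for small~$\eps$.
\end{proof}

\begin{prop} \label{mackey-prop}
 Let $(x_i)$ be a sequence converging to zero in a nuclear
LF-space~$F$.
 Then there are positive numbers $\omega_i\to\infty$ such that
$\omega_ix_i\to0$ in~$F$.
\end{prop}

\begin{proof}
 For a finite sequence of integers $s=(s_1,\dots,s_N)$ with $s_r>r$,
let $A_s$ be the set of all continuous linear forms $\phi$ on $F$ such
that $|\phi|\le s_r\|\cdot\|_{r,s_r}$ on $F_r$ for $1\le r\le N$.
 Put
$$
 p_s(x)=\sup\nolimits_{\phi\in A_s}|\phi(x)|\,\in\,[0,\infty].
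$$
 Call the sequence $s$ \emph{good} if $p_s(x_i)\to0$ as $i\to\infty$.

 We claim that every infinite sequence of integers $\gamma_r>r$ has
a good initial segment $\gamma|N=(\gamma_1,\dots,\gamma_N)$.
 Suppose not.
 Then, for every~$N$, there is $0<\eps_N<1/N$ such that
$p_{\gamma|N}(x_i)>2\eps_N$ for infinitely many~$i$.
 Choose an integer $K_N>\exp(\eps_N^{-3})$.
 Every continuous linear form tends to zero on the sequence $(x_i)$.
 So we can choose successively indices $i_1<\dots<i_{K_N}$ and forms
$\phi_1,\dots,\phi_{K_N}\in A_{\gamma|N}$ with
$$
 |\phi_\nu(x_{i_\nu})|>2\eps_N
 \qquad\text{and}\qquad
 |\phi_\nu(x_{i_\mu})|<\eps_N\quad\text{for }\mu>\nu.
$$
 Let $q$ be the supremum of the absolute values of all the forms chosen
in this way, for all~$N$.
 On a given step $F_r$, all but finitely many of these forms are
dominated by $\gamma_r\|\cdot\|_{r,\gamma_r}$.
 So $q$ is a continuous seminorm on~$F$.
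 For every~$N$, the bounded set $\{x_i\}$ contains $K_N$ points at
mutual $q$-distances greater than~$\eps_N$.
 This contradicts Lemma~\ref{entropy-lem} and proves the claim.

 There are only countably many good sequences.
 By a diagonal argument, there are positive numbers $\omega_i\to\infty$
such that $\omega_ip_s(x_i)\to0$ for every good~$s$.
 Now let $q$ be any continuous seminorm on $F$, let $\gamma$
control~$q$, and let $s$ be a good initial segment of~$\gamma$.
 Every linear form dominated by $q$ belongs to~$A_s$.
 So $q\le p_s$ by the Hahn--Banach theorem, and $q(\omega_ix_i)\to0$.
\end{proof}

 An LF-space is called \emph{sequentially retractive} if every sequence
converging to zero in it lies in some step and converges to zero there.
 We will use the theorem of Wengenroth~\cite{Wen96} that \emph{every
sequentially retractive LF-space is complete}.
 More precisely, he proved that such spaces are acyclic, and acyclic
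LF-spaces are complete by a theorem of Palamodov~\cite{Pal}; see
\cite[Chapter~6]{Wen03} for both results.

\begin{thm} \label{nuclear-thm}
 Every regular nuclear LF-space is complete.
 In particular, every quasi-complete nuclear LF-space is complete.
\end{thm}

\begin{proof}
 Let $x_i\to0$ in such a space~$F$, and choose $\omega_i$ as in
Proposition~\ref{mackey-prop}.
 The sequence $(\omega_ix_i)$ is bounded in~$F$.
 By regularity, it is bounded in some step~$F_r$.
 Hence $x_i\to0$ in~$F_r$.
 So $F$ is sequentially retractive, and therefore complete.
\end{proof}

\begin{conc} \label{final-conc}
 The completeness of an LF-space can\emph{not} be tested on its bounded
subsets.
 This remains so when all the closed bounded subsets are compact,
the space is a Schwartz space, and the steps are separable and
hilbertizable (Theorem~\ref{main-thm}).
 A similar failure occurs for linear topologies over any discrete field
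(Theorem~\ref{linear-thm}).

 Over $\mathbb R$ and $\mathbb C$, testing on bounded subsets does
suffice if the steps are Banach spaces (Grothendieck), if they are
Montel spaces (Wengenroth), or if the limit space is nuclear
(Theorem~\ref{nuclear-thm}).
 In the first two of these statements the steps cannot be replaced by
arbitrary reflexive Fr\'echet spaces, and in the third one the nuclear
space cannot be replaced by a Schwartz space.
\end{conc}

\begin{thebibliography}{99}

\bibitem{AK}
 I.~Amemiya, Y.~K\=omura.
 \"Uber nicht-vollst\"andige Montelr\"aume.
\textit{Math.\ Ann.} \textbf{177}, p.~273--277, 1968.

\bibitem{Bie}
 K.~D.~Bierstedt.
 An introduction to locally convex inductive limits.
 In: \textit{Functional analysis and its applications} (Nice, 1986),
World Scientific, 1988, p.~35--133.

\bibitem{BW}
 J.~Bonet, S.-A.~Wegner.
 Exact sequences of regular LF-spaces.
 Preprint \texttt{arXiv:2611.34477}.

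\bibitem{Gr54}
 A.~Grothendieck.
 Sur les espaces $(F)$ et $(DF)$.
\textit{Summa Brasil.\ Math.} \textbf{3}, p.~57--123, 1954.

\bibitem{Gr55}
 A.~Grothendieck.
 Produits tensoriels topologiques et espaces nucl\'eaires.
\textit{Mem.\ Amer.\ Math.\ Soc.} \textbf{16}, 1955.

\bibitem{Kom}
 Y.~K\=omura.
 Some examples on linear topological spaces.
\textit{Math.\ Ann.} \textbf{153}, p.~150--162, 1964.

\bibitem{Koe}
 G.~K\"othe.
 Topological vector spaces~I.
 Springer, 1969.

\bibitem{LW}
 M.~M.~Lawson, S.-A.~Wegner.
 Homological surrogates in topological and bornological analysis.
 Preprint \texttt{arXiv:2609.40304}.

\bibitem{MV}
 R.~Meise, D.~Vogt.
 Introduction to functional analysis.
 Oxford University Press, 1997.

\bibitem{Pal}
 V.~P.~Palamodov.
 Homological methods in the theory of locally convex spaces.
\textit{Russian Math.\ Surveys} \textbf{26}, \#1, p.~1--64, 1971.

\bibitem{Pos}
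 L.~Positselski.
 Exact categories of topological vector spaces with linear topology.
 \texttt{arXiv:2012.15431}.

\bibitem{Pros}
 F.~Prosmans.
 Derived categories for functional analysis.
\textit{Publ.\ Res.\ Inst.\ Math.\ Sci.} \textbf{36}, p.~19--83, 2000.

\bibitem{RD}
 W.~Roelcke, S.~Dierolf.
 Uniform structures on topological groups and their quotients.
 McGraw-Hill, 1981.

\bibitem{Vogt}
 D.~Vogt.
 Regularity properties of (LF)-spaces.
 In: \textit{Progress in functional analysis},
North-Holland Math.\ Studies \textbf{170}, 1992, p.~57--84.

\bibitem{Weg}
 S.-A.~Wegner.
 A homological approach to (Grothendieck's) completeness problem for
regular LB-spaces.
 Preprint \texttt{arXiv:2512.13161}.

\bibitem{Wen96}
 J.~Wengenroth.
 Acyclic inductive spectra of Fr\'echet spaces.
\textit{Studia Math.} \textbf{120}, p.~247--258, 1996.

\bibitem{Wen03}
 J.~Wengenroth.
 Derived functors in functional analysis.
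\textit{Lecture Notes in Math.} \textbf{1810}, Springer, 2003.

\end{thebibliography}

\end{document}
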